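\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}
\pagestyle{plain}

\title{Local stability and asymptotic Chow-stability\\
of varieties with canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a canonical model of general type, or a polarized Calabi--Yau variety with canonical singularities, is asymptotically Chow-stable as soon as its local rings satisfy a uniform version of Mumford's stability condition. The variety and its singular locus may have any dimension. The local condition is in fact equivalent to a uniform version of asymptotic Chow-stability.
\end{abstract}
\maketitle

\section{Introduction}

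Asymptotic stability of a polarized variety imposes a condition on each of its singular points (Mumford \cite{Mu}, Proposition 3.12). We prove a converse for canonical models and for Calabi--Yau varieties.

Let $L$ be an ample line bundle on a complex projective variety $X$ of dimension $n$. We write line bundles additively, and for $k\gg1$ we put
$$
R_k:=H^0(X,kL),\qquad N_k:=\dim R_k,\qquad V_k:=k^nL^n/n!.
$$
A {\it filtration} $W$ of $R_k$ is a sequence of subspaces $R_k=W_0\supset W_1\supset\dots\supset W_T$. For real $t\in[0,T]$, put $W_t:=W_{\lceil t\rceil}$. Let $W_{m,w}\subset R_{mk}$ be the sum of the products $W_{i_1}\cdots W_{i_m}$ with $i_1+\dots+i_m\ge w$, and set
$$
h(t):=\dim R_k/W_t,\qquad
g(t):=\lim_{m\to\infty}m^{-n}\dim R_{mk}/W_{m,mt}.
$$
The limit exists by \cite{KK} (see also \cite{BC}). The {\it Chow weight} of $W$ is
$$
\operatorname{Ch}(W):=\frac{V_k}{N_k}\int_0^Th-\int_0^Tg .
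$$
If $W_T\ne0$, then $(n+1)!\int_0^Tg$ is Mumford's multiplicity of the weighted flag. By \cite{Mu}, Proposition 2.6 and Theorem 2.9, $(X,kL)$ is Chow-stable (resp.\ Chow-semistable) if and only if $\operatorname{Ch}(W)>0$ (resp.\ $\ge0$) whenever $W_1\ne R_k$ and $W_T\ne0$.

Put $\nu(t):=0$ if $W_t=R_k$. Otherwise put $\nu(t):=k^b$, where $b$ is the dimension of the base locus of $W_t$, with $b:=0$ if this locus is empty.

\medskip\noindent
{\em Definition $1.1$}. $(X,L)$ is {\it uniformly asymptotically Chow-stable} if there is $c>0$ such that $\operatorname{Ch}(W)\ge c\int_0^T\nu$ for all $k\gg1$ and all filtrations $W$ of $R_k$ with $W_T\neq0$.

\medskip
This implies that $(X,kL)$ is Chow-stable for all $k\gg1$, that is, $(X,L)$ is asymptotically Chow-stable. By \cite{Ma}, the latter property is equivalent to asymptotic Hilbert-stability.

Next, let $(O,\fm)$ be a Noetherian local ring of dimension $d\ge1$. We write $\ell(\cdot)$ for the colength of an ideal and $e(\cdot)$ for its multiplicity. The ring $O$ is {\it Lech-stable} \cite{MS} if $e(\fa)\le d!\,\ell(\fa)$ for all $\fm$-primary ideals $\fa$. It is {\it semistable} \cite{Mu} if $O[[z]]$ is Lech-stable. To a chain $\fm\supset\fa_1\supset\dots\supset\fa_T$ of $\fm$-primary ideals, $T\ge 1$, we attach the ideal $I:=(z^T,\fa_1z^{T-1},\dots,\fa_T)$ of $O[[z]]$. Taking the infimum over all chains, we put
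$$
\sigma(O):=\inf\ \frac1T\Big\{\ell(I)-\frac{e(I)}{(d+1)!}\Big\}.
$$
Passing to initial ideals in $z$ shows that $O$ is semistable if and only if $\sigma(O)\ge0$.

\medskip\noindent
{\em Definition $1.2$}. $X$ has {\it uniformly stable singularities} if there is $c_0>0$ such that $\sigma(\cO_{X,Z})\ge c_0/\deg_LZ$ for all subvarieties $Z\subsetneq X$.

\medskip
This does not depend on $L$. It holds in particular if $\sigma$ has a positive lower bound on the local rings $\cO_{X,Z}$. Regular local rings, and more generally Lech-stable ones, have $\sigma\ge1/2$ (Lemma 6.1).

Suppose that $X$ has canonical singularities and $K_X\equiv\lambda L$ with $\lambda\ge0$. Then $(X,L)$ is K-stable by Odaka \cite{Od}. Asymptotic stability is more restrictive: semistable points have multiplicity at most $(n+1)!$, whereas canonical singularities have unbounded multiplicity when $n\ge3$. It was proved for canonical surfaces by Gieseker \cite{Gi}, for smooth $X$ by Donaldson \cite{Do} (together with \cite{Zh}), and recently for K3 surfaces with Du Val singularities by Li \cite{Li}. The local theory was developed by Ma and Smirnov \cite{MS}. We know of no published criterion of this kind for singular $X$ of dimension at least three. Our main concern is a singular locus of arbitrary dimension.

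\medskip\noindent
{\bf Main Theorem.} {\em Let $X$ be a complex projective variety of dimension $n\ge2$ with canonical singularities, and let $L$ be ample with $K_X\equiv\lambda L$, $\lambda\ge0$.
\newline
{\rm(a)} If $X$ has uniformly stable singularities, then $(X,L)$ is uniformly asymptotically Chow-stable. In particular, it is asymptotically Chow-stable and asymptotically Hilbert-stable.
\newline
{\rm(b)} Conversely, if $(X,L)$ is uniformly asymptotically Chow-stable, then $X$ has uniformly stable singularities. If $(X,L)$ is asymptotically Chow-semistable, then $\sigma(\cO_{X,Z})\ge0$ for all subvarieties $Z\subsetneq X$.}

\medskip\noindent
{\bf Corollary.} {\em Such a pair $(X,L)$ is asymptotically Chow-stable if all the rings $\cO_{X,Z}$ are Lech-stable. This applies, in every dimension, if $X$ has compound Du Val singularities, isolated or not. It also applies to the theta divisor of a general curve of genus at least $3$.}

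\medskip
Thus uniform asymptotic Chow-stability is completely determined by the local rings. For ordinary asymptotic Chow-stability, the case that we leave open is the borderline one, where all local rings are semistable but the condition of Definition 1.2 fails.

We outline the proof of (a). The levels $t$ at which $h(t)$ is comparable to $k^n$ are treated modulo a single prime $p$. We compare dimensions of linear systems at the exponents $k,pk,p^2k,\dots$, and the increments add up to the canonical term of Riemann--Roch, with an error independent of the filtration. The levels at which $h(t)$ is small are treated by induction on $n$. We show that a corrected weight is monotone along a decreasing geometric sequence of exponents, the differences being controlled by weights on a generic hyperplane section. At a suitable exponent, the weight is bounded below by a sum of local terms, up to a small error. Summing inequalities between weights along a multiplicative sequence of exponents is a device of Mabuchi \cite{Ma}. The comparison of colengths and multiplicities by Frobenius is familiar from Hilbert--Kunz theory (cf.\ \cite{Ha}).

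Section 2 contains three elementary lemmas. In Section 3 we deduce Main Theorem from two estimates, Lemmas 3.1 and 3.2, which are proved in Sections 4 and 5. The Appendix treats local rings and proves the Corollary.

\section{Filtrations and their base ideals}

The induction requires ground fields that are not algebraically closed. From now on, varieties are geometrically integral, subvarieties are integral closed subschemes, and dimensions and degrees are taken over the ground field. The definitions above make sense in this setting. Constants, and the bounds implicit in ``$k\gg1$'', never depend on $k$, on $t$ or on the filtration. The letter $C$ may change its value.

For a filtration $W$ of $R_k$, let $\fa_t$ be the base ideal of $W_t$, and let $\fb_{m,w}$ be the sum of the products $\fa_{i_1}\cdots\fa_{i_m}$ with $i_1+\dots+i_m\ge w$. Put
$$
v(t):=V_k-g(t)=\lim_{m\to\infty} m^{-n}\dim W_{m,mt}.
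$$
We always take $k$ so large that $kL$ is globally generated and $\bigoplus_mR_{mk}$ is generated by $R_k$. The next lemma uses nothing else, so it also holds for base ideals taken on a resolution of a normal $X$.

\medskip\noindent
{\bf Lemma 2.1.} {\em There is $w_0$, depending on $W$, such that
$$
W_{m,w}\subset H^0(\fb_{m,w}\otimes mkL)\subset W_{m,w-w_0}\qquad\text{for all $m$ and $w$.}
$$
Hence $v(t)=\lim m^{-n}h^0(\fb_{m,mt}\otimes mkL)$ for almost all $t$.}

\medskip\noindent
{\em Proof}: The algebra $S:=\bigoplus_{m,w\in\mathbb Z_{\ge0}}W_{m,w}$ is finitely generated, and $\bigoplus\fb_{m,w}\otimes mkL$ is a quotient of $\cO_X\otimes S$. Its global sections therefore form a finite $S$-module. Choose generators of bidegrees $(m_i,w_i)$. They lie in $R_{m_ik}=W_{m_i,0}$, so we may take $w_0:=\max w_i$. The last assertion holds at every point of continuity of the monotone function $v$. \qed

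\medskip
In particular, the {\it saturation} of $W$, obtained by replacing $W_t$ by $H^0(\fa_t\otimes kL)$, has the same $g$ almost everywhere. The next lemma is a weak form of Macaulay's bound.

\medskip\noindent
{\bf Lemma 2.2.} {\em Let $P$ be a finite graded module over a standard graded polynomial ring. There is $C$ such that $\dim Q_{i+1}\le(1+C/i)\dim Q_i$ for all graded quotients $Q$ of $P$ and all $i\ge C$.}

\medskip\noindent
{\em Proof}: We may take $P$ free and pass to initial submodules. Up to shifts of degree, this reduces us to the quotient of a polynomial ring in $r$ variables by a monomial ideal. Count the pairs $(f,x_l)$ for which the monomial $fx_l$ is nonzero in $Q_{i+1}$, each weighted by the exponent of $x_l$ in $fx_l$. This gives $(i+1)\dim Q_{i+1}\le(i+r)\dim Q_i$. \qed

\medskip\noindent
{\bf Lemma 2.3.} {\em For every filtration and every $\beta>0$, there is an integer $T'\in[0,T]$ with}
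$$
h(T')\le\beta,\qquad \max\{h(T'),\beta/16\}\,(T-T')\le\frac12\int_0^Th.
$$

\noindent
{\em Proof}: Put $\beta_l:=2^{-l}\beta$ for $1\le l\le4$. The sum of those $\beta_l$ that are less than $h(t)$ is at most $2h(t)$. Hence $\beta_l\,|\{h>\beta_l\}|\le\frac12\int_0^Th$ for some $l$. Let $T'$ be the largest $t$ with $h(t)\le\beta_l$. \qed

\section{Proof of Main Theorem}

In the following two lemmas, $X$ is a projective variety with canonical singularities over a field of characteristic zero, and $L$ is any ample line bundle.

\medskip\noindent
{\bf Lemma 3.1.} {\em Let $n\ge2$. Let $\lambda\ge0$ be rational with $\lambda L-K_X$ ample or numerically trivial, and put $\omega_k:=1+\lambda n/(2k)$.
\newline
{\rm(a)} For $k\gg1$, we have $g(t)\le h(t)+Ck^{n-1}$ for almost all $t$ with $W_t\ne0$.
\newline
{\rm(b)} There is $\alpha\in(0,1)$ with the following property. Given $\theta\in(0,1]$ and $\eta>0$, there is $C$ such that, for $k\gg1$,
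$$
\int_{T'}^{T''}(\omega_kh-g)\ \ge\ \frac{\alpha}{\theta k}\int_{T'}^{T''}\big(h-h(T')\big)-Ck^{n-3/2}(T''-T')
$$
for all integers $0\le T'\le T''\le T$ with $\dim W_{T''}\ge\eta k^n$ and $h(T'')<N_{\lceil\theta k\rceil}$.}

\medskip\noindent
{\bf Lemma 3.2.} {\em Let $n\ge1$, and assume that $X$ has uniformly stable singularities. Put $\pi:=(g-h)_++\nu$, where $x_+:=\max\{x,0\}$. For every $\Lambda>0$, there are $\varepsilon,c\in(0,1/2)$ such that, for $k\gg1$,
$$
\int_0^{T'}(h-g)\ \ge\ \int_0^{T'}\Big(\frac{\Lambda}{k}\,h+c\,\pi\Big)
$$
for all integers $T'\in[0,T]$ with $h(T')\le\varepsilon k^n$.}

\medskip\noindent
{\em Proof of {\rm(a)} of Main Theorem}: Take $\varepsilon$ and $c$ from Lemma 3.2 with $\Lambda=1$. We may assume that $\varepsilon\le L^n/(4\,n!)$. Let $W_T\ne0$, and choose $T'$ by Lemma 2.3 with $\beta=\varepsilon k^n$. Then
\begin{equation}
\int_0^{T'}(\omega_kh-g)\ge\int_0^{T'}\Big(\frac{\alpha}{k}h+c\nu\Big),
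\qquad
k^{n-1}(T-T')\le\frac{8}{\varepsilon k}\int_0^Th. \tag{3.3}
\end{equation}
For $0<\eta<\varepsilon$, let $T''\ge T'$ be the largest integer with $\dim W_{T''}\ge\eta k^n$. On $(T',T'']$ we use Lemma 3.1(b) with $\theta=1$.

It remains to treat $t\in(T'',T]$. Multiplication by powers of a nonzero element of $W_T$ gives
$$
v(t)\ge\Big(\frac{T-t}{T-t'}\Big)^nv(t'),\qquad t'<t.
$$
By Lemma 3.1(a), $v(t')\ge V_k/2$ for almost all $t'<T'$, and also $v(0)=V_k$. Hence $v(t)\ge2\eta k^n$ outside a set of measure at most $C\eta^{1/n}(T-T')$, with $C$ independent of $\eta$. Outside this set, for $k\gg1$,
$$
h(t)-g(t)=v(t)-\dim W_t-(V_k-N_k)\ge\eta k^n-Ck^{n-1}\ge\frac\alpha kh(t).
$$
On this set, $h-g\ge\alpha h/k-Ck^{n-1}$ by Lemma 3.1(a). Adding the three intervals, we obtain
\begin{align*}
\int_0^T(\omega_kh-g)\ \ge\ &\frac\alpha k\Big\{\int_0^Th-h(T')(T-T')\Big\}+c\int_0^{T'}\nu\\
&-\big(C\eta^{1/n}+C_\eta k^{-1/2}\big)k^{n-1}(T-T').
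\end{align*}
The expression in braces is at least $\frac12\int_0^Th$. Moreover, $V_k/N_k=\omega_k+O(k^{-2})$ by Riemann--Roch. Take first $\eta$ small and then $k$ large. In view of (3.3),
$$
\operatorname{Ch}(W)\ \ge\ \frac{\alpha}{4k}\int_0^Th+c\int_0^{T'}\nu .
$$
Since $\nu\le k^{n-1}$, the first term is at least $(\alpha\varepsilon/32)\int_{T'}^T\nu$, again by (3.3). This proves (a). \qed

\medskip\noindent
{\em Proof of {\rm(b)} of Main Theorem}: We extend Mumford's argument for closed points. Let $Z$ have dimension $b$ and codimension $d\ge1$. A chain in $\cO_{X,Z}$ extends to a chain of primary ideal sheaves $\fa_t$ on $X$. The associated ideal $I$ then extends to an ideal sheaf on $X\times\mathbb A^1$. Let $s_i$ be the $i$-dimensional Segre class of the subscheme that it defines.

For $k$ large with respect to the chain, $W_t:=H^0(\fa_t\otimes kL)$ has base ideal $\fa_t$. By \cite{Mu}, Proposition 2.6, and \cite{Fu}, Sections 4.3 and 4.4,
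$$
(n+1)!\int_0^Tg=\sum_{i\le b}\binom{n+1}{i}(kL)^i\cdot s_i,\qquad s_b=e(I)[Z].
$$
Also $\int_0^Th=\ell(I)\deg_LZ\cdot k^b/b!+O(k^{b-1})$. Hence, for a fixed chain,
$$
\lim_{k\to\infty}\frac{\operatorname{Ch}(W)}{k^b}=\frac{\deg_LZ}{b!}\Big\{\ell(I)-\frac{e(I)}{(d+1)!}\Big\}.
$$
Since $\int_0^T\nu=Tk^b$, both assertions follow. \qed

\section{Proof of Lemma 3.1}

\noindent
{\em Step $1$: Reduction modulo $p$}. We may assume that the ground field is algebraically closed. Let $Y\to X$ be a projective resolution; pullbacks are omitted from the notation. Since $X$ has canonical singularities,
\begin{equation}
K_Y\equiv\lambda L-B+E,\qquad B\text{ nef},\quad E\ge0,\quad E\cdot L^{n-1}=0, \tag{4.1}
\end{equation}
where $B=\lambda L-K_X$. Spread these data out over a finitely generated ring, and fix one general point of it with values in $F:=\overline{\mathbb F}_p$. There $Y$ is smooth and birational to the normal variety $X$. The divisor $B$ is still ample on $X$ or numerically trivial, so (4.1) persists. Moreover, $R_k$ commutes with base change for $k\gg1$.

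The chosen point extends to a place of the ground field with values in $F$. Intersect each $W_t$ with the lattice of sections over the valuation ring, and reduce. The resulting filtration has the same $h$, and its $g$ is at least the original one, since $\dim W_{m,w}$ can only drop. So it suffices to work on $Y$ over $F$.

We take base ideals on $Y$, and we may assume that $W$ is saturated on $Y$. Indeed, saturation lowers $h$ and preserves $g$ almost everywhere. For $k\gg1$, the inequalities in (a) and (b) remain true when $h$ is increased.

Fix a very ample $A$ on $Y$ such that $A-L$ is globally generated. Below, $q$ is a power of $p$, and $\fa^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $\fa$. Constants do not depend on $q$.

\medskip\noindent
{\em Step $2$: A first order bound}. Bounds of the following type are known; see \cite{YZ}.

\medskip\noindent
{\bf Lemma 4.2.} {\em Let $D$ be an integral projective scheme of dimension $d$ over a field $F'$ of characteristic $p$ with $[F':F'^p]<\infty$, and let $A$ be ample on $D$. There is $b$ such that $h^0(N)\le\vol(N+bA)/d!$ for all line bundles $N$ on all integral blow-ups of $D$.}

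\medskip\noindent
{\em Proof}: Let $f_1,\dots,f_r$ generate the function field $\Omega$ of $D$ over $\Omega^p$. The monomials in the $f_i$ with exponents less than $q$ contain a basis of $\Omega$ over $\Omega^q$, which has $q^d[F':F'^q]$ elements. After clearing denominators, this basis lies in $H^0(qbA)$, with $b$ independent of $q$. Multiply it by the $q$-th powers of a basis of $H^0(N)$. The products are linearly independent over $F'^q$. Hence $h^0(q(N+bA))\ge q^dh^0(N)$, and we let $q\to\infty$. \qed

\medskip
Fix $t$ with $W_t\ne0$ at which the last assertion of Lemma 2.1 holds, and write $\fa:=\fa_t$. On the blow-up $Y'$ of $\fa$, the line bundle $M:=\fa\cO_{Y'}\otimes kL$ is globally generated, and $kL-M$ is effective. Thus $M^iA^{n-i}\le k^iA^n$. Lemmas 2.1 and 4.2, with $\fa^m\subset\fb_{m,mt}$, give
\begin{equation}
v(t)\ \ge\ M^n/n!\ \ge\ \dim W_t-Ck^{n-1}. \tag{4.3}
\end{equation}
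This proves (a). From now on $t\in(T',T'']$, so that $M^n\ge\eta k^n$ for $k\gg1$.

\medskip\noindent
{\em Step $3$: From $q$ to $pq$}. Put $\fc:=\fa^{[q]}$ and
\begin{gather*}
u_q(s):=h^0\big(Y,\fc\otimes(qkL+sA)\big),\qquad
d_q:=\frac{M^n}{n!}-\frac{u_q(0)}{q^n},\\
\rho:=\frac{(qM)^{n-1}\cdot A}{(n-1)!},\qquad
\kappa:=\frac{M^{n-1}\cdot K_Y}{2(n-1)!}.
\end{gather*}
Since $\fc\cO_{Y'}=\fa^q\cO_{Y'}$, Lemma 4.2 gives $u_q(s)\le\vol(qM+(s+b)A)/n!$. In particular $d_q\ge-Ck^{n-1}$. Also $|\kappa|\le Ck^{n-1}$.

The function $u_q$ is convex on $\mathbb Z$. To see this, let $U_s$ be the space of dimension $u_q(s)$ above. Choose $x,y\in H^0(A)$ with no common component, such that $x$ is a nonzerodivisor modulo $\fc$. Then $xU_s+yU_s\subset U_{s+1}$ and $xU_s\cap yU_s=xyU_{s-1}$.

Put $S:=\lceil\sqrt{qk}\,\rceil$ and $s:=S-b$. The number $\zeta:=sM^{n-1}A/(qM^n)$ is at most $C(qk)^{-1/2}$, and $(qM+sA)^n\ge q^nM^n(1+n\zeta)$. The concavity of $\vol^{1/n}$ on the big cone \cite{LM} gives
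$$
\vol(qM-sA)\le q^nM^n\big(2-(1+n\zeta)^{1/n}\big)^n\le q^nM^n(1-n\zeta+C\zeta^2),
$$
and this is trivial if $qM-sA$ is not big. Hence
$$
u_q(-S)\le q^nM^n/n!-S\rho+C(qk)^{n-1}.
$$
By convexity, for every positive integer $b_1$,
\begin{equation}
u_q(b_1)-u_q(0)\ \ge\ b_1\rho-\frac{b_1}{S}\big\{q^nd_q+C(qk)^{n-1}\big\}. \tag{4.4}
\end{equation}

Let $\mathcal E$ be the direct image of $\cO_Y$ under Frobenius. It is locally free of rank $r:=p^n$, and $c_1(\mathcal E)\equiv\frac12p^{n-1}(p-1)K_Y$ by Grothendieck--Riemann--Roch. By the projection formula,
$$
u_{pq}(0)=h^0(\fc\mathcal E\otimes qkL).
$$
Fix $b_1$ such that $\mathcal E^\vee(b_1A)$ is globally generated and $rb_1A-c_1(\mathcal E)$ is ample. Extend scalars to the function field $F'$ of the affine space $\operatorname{Hom}(\mathcal E,\cO(b_1A)^r)$. The generic homomorphism gives an exact sequence
$$
0\to\mathcal E\xrightarrow{\ \phi\ }\cO(b_1A)^r\to\mathcal Q\to0 .
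$$
Locally over $Y$, the universal degeneracy locus is the product of $Y$, an affine space and the hypersurface of singular $r\times r$ matrices. So its generic fiber $D:=\{\det\phi=0\}$ is integral. Moreover, $D$ neither contains, nor lies in, a proper subvariety defined over $F$. The sheaf $\mathcal Q$ is killed by $\det\phi$, has projective dimension one, and has length one at the generic point of $D$. Hence it is torsion-free of rank one on $D$, and it embeds in some $\cO_D(b_2A)$. None of these choices depends on $k$, $q$ or $W$.

As $\det\phi$ is a nonzerodivisor modulo $\fc$, the map $\phi$ stays injective modulo $\fc$. Therefore $H^0(\fc\mathcal E\otimes qkL)$ is the kernel of
$$
H^0\big(\fc\otimes(qkL+b_1A)\big)^r\to H^0\big(D,\fc\cO_D\otimes(qkL+b_2A)\big).
$$
Apply Lemma 4.2 to $qM+b_2A$ on the strict transform of $D$ in $Y'$. The target then has dimension at most
$$
\frac{(qM+CA)^{n-1}\cdot D}{(n-1)!}\ \le\ rb_1\rho-(pq)^{n-1}(p-1)\kappa+C(qk)^{n-2}.
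$$
Combining this with (4.4), and dividing by $(pq)^n$, we obtain
$$
d_{pq}-\frac{\kappa}{pq}\ \le\ d_q-\frac\kappa q+\frac{C}{\sqrt{qk}}\big(|d_q|+k^{n-1}\big).
$$
Choose $C_0$ so that $y_q:=d_q-\kappa/q+C_0k^{n-1}$ is always at least $k^{n-1}$. Then $y_{pq}\le(1+C(qk)^{-1/2})y_q$. Multiplying over $q=1,p,p^2,\dots$, we get $y_q\le(1+\beta_k)y_1$ for all $q$, where $\beta_k:=Ck^{-1/2}\le1$. Thus
\begin{equation}
\limsup_{q\to\infty}d_q\ \le\ (1+\beta_k)(d_1-\kappa)+Ck^{n-3/2}. \tag{4.5}
\end{equation}

\medskip\noindent
{\em Step $4$: Sections outside the Frobenius power}. Put $j:=\lceil\theta k\rceil$. For $k\gg1$, the bundle $(k-j)L$ is globally generated. Multiplication by a general section of it embeds $R_j/H^0(\fa_{T''}\otimes jL)$ in $R_k/W_{T''}$. Since $h(T'')<N_j$, there is a nonzero section $f\in H^0(\fa_{T''}\otimes jL)$.

Put $\gamma:=1/(4jA^n)$, and define $t^-\le t$ by $t=\gamma T''+(1-\gamma)t^-$. We set $\fa_{t^-}:=\cO_Y$ if $t^-<0$. For $q$ large and $m:=\lceil\gamma q\rceil$, we have
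$$
f^m\fa_{t^-}^{[q]}\ \subset\ \fa_{T''}^m\,\fa_{t^-}^{q-m}\ \subset\ \fb_{q,qt},
$$
where we use local trivializations. At every closed point $y$, the order of $f^m$ is at most $mjA^n\le q/2$. If $x_1^{e_1}\cdots x_n^{e_n}$ is its initial monomial in a local degree order, the ideal generated by $f^m$ in $\cO_y/\fm_y^{[q]}$ has dimension at least $\prod(q-e_i)\ge q^n/2$. The space
$$
U:=f^mH^0\big((n+1)qA-mjL\big)\subset H^0\big((n+1)qA\big)
$$
maps onto this ideal, because $nqA$ separates $nq$-jets and $qA-mjL$ is globally generated.

Choose a closed point $y$ on each associated subvariety of $\cO_Y/\fa_t$, and take $\lceil q^n/2\rceil$ general elements $\varphi_i\in U$. At each chosen point, they form part of a basis of $\cO_y$ over $\cO_y^q$. Put $L':=kL-(n+1)A$. For $f_i\in H^0(\fa_{t^-}\otimes L')$, the section $\sum f_i^q\varphi_i$ of $qkL$ lies in $\fb_{q,qt}$. It lies in $\fa_t^{[q]}$ only if every $f_i$ lies in $\fa_t$ at the chosen points, and hence everywhere. Setting
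$$
\tilde h(t):=h^0(L')-h^0(\fa_t\otimes L'),\qquad\Delta(t):=\tilde h(t)-\tilde h(t^-)\ge0,
$$
we conclude that $h^0(\fb_{q,qt}\otimes qkL)\ge u_q(0)+\frac12q^n\Delta(t)$. By Lemma 2.1 and (4.5),
$$
v(t)-M^n/n!\ \ge\ \tfrac12\Delta(t)-(1+\beta_k)(d_1-\kappa)-Ck^{n-3/2}.
$$
The left side is nonnegative by (4.3), so we may divide the right side by $1+\beta_k\le2$. Since $d_1=M^n/n!-\dim W_t$, this gives
\begin{equation}
v(t)\ \ge\ \dim W_t+\kappa+\tfrac14\Delta(t)-Ck^{n-3/2}. \tag{4.6}
\end{equation}

\medskip\noindent
{\em Step $5$: Conclusion}. Put $\kappa_0:=(kL)^{n-1}\cdot K_Y/(2(n-1)!)$, so that $V_k=N_k+\kappa_0+O(k^{n-2})$. The class $(kL)^{n-1}-M^{n-1}$ is nonnegative on nef divisors, and $kL\cdot M^{n-1}\ge M^n$. Hence (4.1) and (4.3) give
$$
\kappa_0-\kappa\le\frac{\lambda L\cdot\big((kL)^{n-1}-M^{n-1}\big)}{2(n-1)!}
\le\frac{\lambda n}{2k}\Big(V_k-\frac{M^n}{n!}\Big)\le\frac{\lambda n}{2k}h(t)+Ck^{n-2}.
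$$
So (4.6) implies $\omega_kh-g\ge\Delta/4-Ck^{n-3/2}$ almost everywhere on $(T',T'']$.

Since $\tilde h$ is nondecreasing, the substitution $t\mapsto t^-$ shows that
$$
\int_{T'}^{T''}\tilde h(t^-)\,dt\le(1-\gamma)\int_{T'}^{T''}\tilde h+\gamma(T''-T')\tilde h(T').
$$
Thus $\int_{T'}^{T''}\Delta\ge\gamma\int_{T'}^{T''}(\tilde h-\tilde h(T'))$. Multiplication by a general section of $(n+1)A$ gives $0\le h-\tilde h\le N_k-h^0(L')\le Ck^{n-1}$. As $\theta k\le j\le2\theta k$, we obtain (b) with $\alpha:=1/(32A^n)$. \qed

\section{Proof of Lemma 3.2}

We make three reductions. First, truncating the filtration at $T'$ can only increase $g$, and $h-g-c\pi$ decreases when $g$ increases. So we may assume that $T'=T$. Second, we may saturate $W$ on $X$. This preserves $g$ almost everywhere and lowers $h$. It changes $\nu$ only from $1$ to $0$, at levels where $h$ drops by at least $1$, and $c\le1-\Lambda/k$. Third, if $W_1=R_k$, then all integrands vanish on $(0,1]$, and deleting this step can only increase $g$ on the remaining ones. Thus we assume that
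$$
W_t=H^0(\fa_t\otimes kL),\qquad\fa_1\ne\cO_X,\qquad h(T)\le\varepsilon k^n .
$$
For any $j\gg1$, let $h_j$ and $g_j$ be the functions of the filtration $H^0(\fa_t\otimes jL)$ of $R_j$, and put $\delta_j:=h_j-g_j$. Let $c_0<1$ be as in Definition 1.2.

\medskip\noindent
{\bf Lemma 5.1.} {\em Let $\tau\le T$ be a positive integer. Suppose that for all $t\le\tau$, the ideal $\fa_t$ has finite colength, and $\fa_t\otimes jL$ is globally generated with vanishing $H^1$. Then $\int_0^\tau\delta_j\ge c_0\tau$.}

\medskip\noindent
{\em Proof}: We may truncate at $\tau$. At each point $x$ where $\fa_\tau$ is not the unit ideal, omit the unit ideals from the chain, and let $I_x$ be the ideal attached to the rest. Then $\ell(I_x^m)=\sum_{w=1}^{m\tau}\ell((\fb_{m,w})_x)$. By Lemma 2.1,
$$
\int_0^\tau\delta_j\ \ge\ \sum_x\deg x\,\Big\{\ell(I_x)-\frac{e(I_x)}{(n+1)!}\Big\}.
$$
All terms are nonnegative, and a zero of $\fa_1$ contributes at least $c_0\tau$. \qed

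\medskip
We argue by induction on $n$. If $n=1$, then $X$ is a smooth curve. For $\varepsilon$ small and $k\gg1$, the line bundles $\fa_t\otimes kL$ have so many sections that their degrees exceed twice the genus. Hence Lemma 5.1 applies with $j=k$ and $\tau=T$. Here $g\le h$ almost everywhere by Lemma 2.1, so $\pi=1$. It suffices to take $\Lambda\varepsilon\le c_0/2$ and $c=c_0/2$. From now on $n\ge2$.

\medskip\noindent
{\em Step $1$: The generic hyperplane section}. Fix $a$ such that $aL$ is very ample and its section ring is generated by $R_a$. Let $H=\{x=0\}$ be the generic member of $|aL|$, defined over a purely transcendental extension of the ground field. This extension changes neither $h_j$ nor $g_j$. The variety $H$ does not depend on the filtration, and its singularities are canonical and uniformly stable (Proposition 6.2).

The exponents $j$ below are large and congruent to $k$ modulo $a$. In particular $R_j/xR_{j-a}=H^0(H,jL)$ and $R_aR_j=R_{j+a}$. Let $h_j^H,g_j^H,\nu_j^H,\pi_j^H$ be the functions of the filtration of $H^0(H,jL)$ by the images of $H^0(\fa_t\otimes jL)$. Since $x$ is a nonzerodivisor modulo each $\fa_t$, Lemma 2.2 gives
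\begin{equation}
h_j-h_{j-a}=h_j^H\le C_1h_j/j. \tag{5.2}
\end{equation}
Moreover, $h_j^H(t)=0$ implies $h_{j+a}^H(t)=0$. After enlarging $C_1$, we also have
\begin{equation}
g_{j+a}\le g_j+(1+C_1/j)\,g_j^H. \tag{5.3}
\end{equation}

To prove (5.3), let $U\subset R_{mj}$ be the space $W_{m,mt}$ at exponent $j$, and let $\bar U$ be its restriction to $H$. The corresponding space at exponent $j+a$ contains $UR_{am}$. Filtering by powers of $x$, we obtain
$$
\operatorname{codim}UR_{am}\le\operatorname{codim}U+\sum_{i=1}^m\operatorname{codim}\bar UR_{ai}.
$$
By Lemma 2.2 on $H$, each summand is at most $(1+C/(mj))^m\operatorname{codim}\bar U$. Dividing by $m^n$ and letting $m\to\infty$ gives (5.3). Hence, for $j'<j''$,
\begin{equation}
\delta_{j''}\ \ge\ \delta_{j'}-h^H_{j'}+h^H_{j''}+\sum_{j'\le j<j''}\big\{h_j^H-(1+C_1/j)g_j^H\big\}. \tag{5.4}
\end{equation}

\medskip\noindent
{\em Step $2$: Monotonicity}. Fix a rational $\lambda>0$ with $\lambda L-K_X$ ample. We may assume that $\Lambda\ge\max\{1,2C_1,\lambda n\}$. Let $\varepsilon_H$ and $c_H$ be given by the induction hypothesis for $H$, with $6\Lambda+1+C_1$ in place of $\Lambda$. Put $\theta:=\alpha/(6\Lambda)$. Choose $\varepsilon$ so that $C_1\varepsilon\le\varepsilon_H$ and $\varepsilon k^n\le\frac12N_{\lceil\theta k\rceil}$ for $k\gg1$. Define
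$$
\Phi(j,\tau):=\int_0^\tau\Big(\delta_j-\frac\Lambda jh_j\Big),\qquad\psi_j:=\frac{h_j^H}{j}+\pi_j^H .
$$
Let $k'$ be the largest integer $\le k/12$ congruent to $k$ modulo $a$. Choose $T'$ by Lemma 2.3 for $h_k$, with $\beta=\varepsilon(k/24)^n$. Then $h_j(T')\le\varepsilon j^n$ for $k'\le j\le k$. We claim that there are constants $c_1>0$ and $k_*$ such that, for $k\ge k_*$,
\begin{equation}
\Phi(k,T)\ \ge\ \Phi(k',T')+c_1\Big\{k^{n-1}(T-T')+\sum_{k'\le j<k}\int_0^{T'}\psi_j\Big\}. \tag{5.5}
\end{equation}

By (5.2), the induction hypothesis applies on $[0,T']$ for each $j$ in this range. In particular $\int_0^{T'}g_j^H\le\int_0^{T'}h_j^H$. So the $j$-th summand of (5.4) has integral at least $\int_0^{T'}(6\Lambda h_j^H/j+c_H\psi_j)$. Also
$$
\Lambda h_{k'}/k'-h_{k'}^H\ge6\Lambda h_{k'}/k,\qquad h_k=h_{k'}+\sum_{k'<j\le k}h_j^H .
$$
For $k\ge6\Lambda$, it follows from (5.4) that
$$
\int_0^{T'}\delta_k\ \ge\ \Phi(k',T')+\frac{6\Lambda}k\int_0^{T'}h_k+c_H\sum_{k'\le j<k}\int_0^{T'}\psi_j .
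$$
On the other hand, Lemma 3.1(b) with $\eta=L^n/(4\,n!)$ gives
$$
\int_{T'}^T\delta_k\ \ge\ \frac{6\Lambda}k\int_{T'}^T\big(h_k-h_k(T')\big)-\frac\Lambda k\int_{T'}^Th_k-Ck^{n-3/2}(T-T').
$$
Add these, and use $h_k(T')(T-T')\le\frac12\int_0^Th_k$. Then $\Phi(k,T)-\Phi(k',T')$ is at least
$$
\frac\Lambda k\int_0^Th_k-Ck^{n-3/2}(T-T')+c_H\sum_{k'\le j<k}\int_0^{T'}\psi_j .
$$
Since $\int_0^Th_k\ge\beta(T-T')/8$, this proves (5.5). We take $k_*$ so large that everything said about large exponents holds from $k_*/24$ on.

\medskip\noindent
{\em Step $3$: Iteration}. The pair $(k',T')$ satisfies the same hypothesis as $(k,T)$. Repeating Step 2, we obtain
$$
k=k_0>k_1>\dots>k_r,\qquad T=T_0\ge T_1\ge\dots\ge T_r,
$$
with $12\le k_i/k_{i+1}\le24$ and $k_*/24\le k_r<k_*$. For $t\in(0,T]$, let $j(t)$ be the smallest $k_i$ with $t\le T_i$, and put
$$
\Gamma(t):=j(t)^{n-1}+\sum_{j(t)\le j<k}\psi_j(t).
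$$
Since $k_r$ is bounded, $\Phi(k_r,T_r)\ge-CT$. Summing (5.5), we get
\begin{equation}
\Phi(k,T)\ge\Phi(k_i,T_i)\ \text{ for all }i,\qquad
\Phi(k,T)\ge c_1\int_0^T\Gamma-C_2T. \tag{5.6}
\end{equation}

By Lemma 3.1(a), $\delta_{j(t)}(t)\ge-Cj(t)^{n-1}$ for almost all $t$. Moreover $h_j^H\le Cj^{n-1}$, and the $j$-th summand of (5.4) is at least $-C\psi_j$. Hence, for almost all $t$,
\begin{equation}
(-\delta_j(t))_+\le C\,\Gamma(t),\qquad j(t)\le j\le k. \tag{5.7}
\end{equation}
If the zero locus of $\fa_t$ has dimension $b\ge1$, then $b\le n-1$ and $\nu_j^H(t)\ge j^{b-1}$, so $k^b\le C\Gamma(t)$. For $b=0$ this bound is trivial. Thus $\pi\le C\Gamma$, and (5.6) yields
$$
\int_0^T\pi\le C\{\Phi(k,T)+C_2T\}.
$$
The lemma asserts that $\Phi(k,T)\ge c\int_0^T\pi$. So it now suffices to show that
\begin{equation}
\Phi(k,T)\ge c_0T/4. \tag{5.8}
\end{equation}
By (5.6), we may assume for this that $\int_0^T\Gamma\le C_3T$, where $C_3:=(C_2+1)/c_1$.

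\medskip\noindent
{\em Step $4$: The choice of an exponent}. For $J=k_i$, let $\tau_J$ be the largest $t\le T_i$ with $h_J^H(t)=0$. We claim that
\begin{equation}
\Gamma(t)\ge J/a\qquad\text{for }t>\tau_J. \tag{5.9}
\end{equation}
If $t>T_i$, then $j(t)>J$. Otherwise $h_j^H(t)\ne0$, and so $\psi_j(t)\ge1$, for $j(t)\le j\le J$. In both cases (5.9) follows. In particular, $\tau_J\ge T/2$ if $J\ge2aC_3$.

Let $t\le\tau_J$. Then the zero locus of $\fa_t$ misses $H$, and so it is finite. By (5.2), $h_j(t)$ is constant for $j\ge J-a$, and hence equal to $\dim H^0(\cO_X/\fa_t)$. Therefore $H^1(\fa_t\otimes(J-a)L)=0$. For $J$ larger than a constant, Serre vanishing on $X$ shows that $\fa_t\otimes JL$ is $0$-regular with respect to $aL$. So Lemma 5.1 applies. Together with (5.6), it gives, for all $J=k_i$ larger than a constant $C_4\ge2aC_3$,
\begin{equation}
\Phi(k,T)\ \ge\ \Phi(J,T_i)\ \ge\ \frac{c_0T}{2}-\int_0^T(\Lambda P_J+Q_J). \tag{5.10}
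\end{equation}
Here $P_J:=h_J/J$ on $(0,T_i]$ and $Q_J:=(-\delta_J)_+$ on $(\tau_J,T_i]$, and both functions are zero elsewhere.

Given $m$, if $k\gg1$, we can choose among the $k_i$ exponents
$$
C_4<J_1<\dots<J_m<k,\qquad J_{l+1}\ge J_l^{\,n}.
$$
We bound the sums over $l$ with constants independent of $m$. The $J_l$ grow at least geometrically, and $P_{J_l}(t)=0$ unless $J_l\ge j(t)$. So (5.2) gives
$$
\sum_lP_{J_l}(t)\ \le\ \frac{2h_{j(t)}(t)}{j(t)}+\sum_{j(t)<j<k}\frac{2h_j^H(t)}j\ \le\ C\,\Gamma(t).
$$
Next, let $l$ be the largest index with $Q_{J_l}(t)\ne0$, if there is one. This term is at most $C\Gamma(t)$ by (5.7). By Lemma 3.1(a) and (5.9), the earlier terms add up to at most
$$
C\sum_{l'<l}J_{l'}^{\,n-1}\ \le\ CJ_l\ \le\ C\,\Gamma(t).
$$
Hence, for one of the $J_l$, the integral in (5.10) is at most $CC_3T/m$. Taking $m$ large gives (5.8), and Lemma 3.2 is proved. \qed

\section{Appendix}

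We collect here the facts on local rings used above. Part (a) of the next lemma is a quantitative counterpart of the result of \cite{MS} that Lech-stable rings are stable. The degeneration argument in (b) goes back to \cite{Mu}; see also \cite{MS}.

\medskip\noindent
{\bf Lemma 6.1.} {\em Let $(O,\fm)$ be a Noetherian local ring of dimension $d\ge1$.
\newline
{\rm(a)} If $O$ is Lech-stable, then $\sigma(O)\ge1/2$.
\newline
{\rm(b)} If $O/fO$ is semistable for a nonzerodivisor $f\in\fm$, then $O$ is Lech-stable.
\newline
{\rm(c)} Let $\fp$ be a prime of $O[y]$ over $\fm$. If $\fp=\fm O[y]$, then $\sigma(O[y]_\fp)\ge\sigma(O)$. If $\fp$ is maximal and $O$ is semistable, then $O[y]_\fp$ is Lech-stable.}

\medskip\noindent
{\em Proof}: (a) Given a chain, put $\fa_0:=O$, form $\fb_{m,w}$ as in Section 2, and set
$$
G(t):=\inf_m\frac{e(\fb_{m,mt})}{d!\,m^d},\qquad 0\le t\le T,
$$
where the unit ideal has multiplicity $0$. Then $G$ is nondecreasing, $G(0)=0$, and $G(t)\le e(\fa_t)/d!\le\ell(\fa_t)$. By the Minkowski inequality for multiplicities \cite{RS}, $G^{1/d}$ is convex, and hence so is $G$. Since the $\fb_{m,mt}$ form a graded family, $\limsup m^{-d}\ell(\fb_{m,mt})\le G(t)$. From $\ell(I^m)=m\int_0^T\ell(\fb_{m,mt})\,dt$ and Fatou's lemma, we get $e(I)/(d+1)!\le\int_0^TG$.

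Cut $[0,T]$ at the points where $G$ takes a positive integer value. On the $l$-th piece, $G$ is convex, starts at $l-1$, and is at most $l$ in the interior. So its mean is at most $l-1/2$. The positive integer $\ell(\fa_t)\ge G(t)$ is at least $l$ in the interior of this piece. Hence $\ell(I)-\int_0^TG\ge T/2$.

(b) The graded ring of the $f$-adic filtration is $(O/fO)[y]$. The initial ideal $\fa^*$ of an $\fm$-primary ideal $\fa$ has the same colength as $\fa$, and $(\fa^*)^m\subset(\fa^m)^*$. Therefore $e(\fa)\le e(\fa^*)\le d!\,\ell(\fa)$.

(c) Let $\fa$ be an ideal of finite colength in $O[y]_\fp$. Let $\fa^{(l)}\subset O$ consist of the coefficients of $y^l$ in the polynomials of degree at most $l$ that map into $\fa$.

Suppose that $\fp$ is maximal, with residue degree $r$. Then $\fa^*:=\bigoplus\fa^{(l)}y^l$ has colength $r\,\ell(\fa)$, and $(\fa^*)^m\subset(\fa^m)^*$. Hence $r\,e(\fa)\le e(\fa^*)\le(d+1)!\,r\,\ell(\fa)$.

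Suppose that $\fp=\fm O[y]$, and let $\fa^\circ$ be the stable value of $\fa^{(l)}$. The image in $O[y]_\fp/\fa$ of the polynomials of degree at most $l$ has $O$-length $l\cdot\ell(\fa)$, up to a bounded error. So $\ell(\fa^\circ)=\ell(\fa)$. The operation $\fa\mapsto\fa^\circ$ preserves inclusions, and $\fa^\circ\fb^\circ\subset(\fa\fb)^\circ$. Applied to a chain, it therefore preserves $T$ and $\ell(I)$, and does not decrease $e(I)$. \qed

\medskip\noindent
{\bf Proposition 6.2.} {\em Let $X$ be a projective variety of dimension at least $2$ in characteristic zero, with canonical and uniformly stable singularities. Then the generic member $H$ of a very ample system $|aL|$ is a variety with the same properties.}

\medskip\noindent
{\em Proof}: By Bertini's theorem, $H$ is geometrically integral. Locally over $X$, it is a localization of $X\times\mathbb A^N$, where $N=\dim|aL|$. So it has canonical singularities.

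Let $Z'\subsetneq H$ be a subvariety whose generic point lies over the generic point of $Z\subset X$. If $Z=X$, then $\cO_{H,Z'}$ is regular, hence Lech-stable by \cite{Le}, and $\sigma(\cO_{H,Z'})\ge1/2$. Otherwise, apply Lemma 6.1(c) one variable at a time. If a maximal ideal occurs at some stage, then $\sigma(\cO_{H,Z'})\ge1/2$ by Lemma 6.1(a) and (c). If not, then $Z'$ is the generic hyperplane section of $Z$. In that case $\deg_LZ'=a\deg_LZ$ and $\sigma(\cO_{H,Z'})\ge\sigma(\cO_{X,Z})$. \qed

\medskip\noindent
{\em Proof of Corollary}: The first assertion follows from Main Theorem and Lemma 6.1(a). For the examples, it suffices by \cite{Le} to consider $Z\subset\operatorname{Sing}X$. We use two results from \cite{MS}: Du Val singularities are Lech-stable, and simple normal crossing singularities are semistable.

Suppose that $X$ has compound Du Val singularities. This means that the section by $n-2$ general hyperplanes through any singular point is Du Val at that point. Cut $X$ by $\dim Z$ generic hyperplanes, over an algebraically closed extension of $\mathbb C$. Let $O'$ be the local ring of this section at one of its points on $Z$. The map $\cO_{X,Z}\to O'$ is flat, and the maximal ideal of the source generates that of the target. So it preserves colengths and multiplicities. Being Du Val is an open condition on the pair formed by a point of $Z$ and a linear section through it. Hence $O'$ becomes Du Val modulo a regular sequence. By repeated use of Lemma 6.1(a) and (b), $O'$ is Lech-stable, and so is $\cO_{X,Z}$.

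Finally, the theta divisor $X$ of a curve has rational hypersurface singularities \cite{Ke}, which are canonical, and $K_X$ is ample by adjunction. Suppose that the curve is general, and that the line bundle at the generic point of $Z\subset\operatorname{Sing}X$ has $h^0=r\ge2$. There $X$ is defined by the determinant of an $r\times r$ matrix \cite{Ke}. By the Gieseker--Petri theorem \cite{Gi2}, its entries form part of a regular system of parameters of the Jacobian along $Z$. Dividing by all the parameters except the $r$ diagonal entries leaves a simple normal crossing singularity. Since $r^2>r$, Lemma 6.1(a) and (b) show that $\cO_{X,Z}$ is Lech-stable. \qed

\end{document}
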